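\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathsf M}
\newcommand{\Lo}{\mathsf L}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title{Many runners reach three quarters of the lonely runner bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ runners start together on a circular track of length one and run at distinct constant speeds. The Lonely Runner Conjecture predicts that every runner is at some time at distance at least $1/n$ from all the others. Spencer conjectured that at least one runner is. For both problems, the published general bounds have the form $(\frac12+o(1))/n$, with the leading constant of the union bound. We prove that, for every $c<\frac34$ and all large $n$, at least $\kappa(c)n$ of the runners reach distance $c/n$, where $\kappa(c)>0$. No assumption is made on the speeds. In particular, the leading constant in Spencer's problem is raised from $\frac12$ to $\frac34$.
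\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and Definitions}

Let $\|x\|$ be the distance from $x\in\R$ to the nearest integer. For a finite set of \emph{speeds} $V\subseteq\R$ and $v\in V$, the \emph{loneliness} of $v$ is
\[
\Lo(V,v):=\sup_{t\in\R}\ \min_{w\in V\setminus\{v\}}\|(w-v)t\|.
\]
For $v\notin R$, put $D(v,R):=\{|w-v|:w\in R\}$. For $d>0$, $0<r<\frac12$ and a set $D$ of positive numbers, put
\[
B(d,r):=\{t\in\R:\|dt\|<r\},\qquad B(D,r):=\bigcup_{d\in D}B(d,r).
\]
The \emph{height} of a pair $(d,d')$ of positive rationals is $a+b$, where $d/d'=a/b$ in lowest terms. A \emph{progression} is a finite arithmetic progression of rationals.

``Periodic'' always means periodic with a rational period. We write $\M[f]$ for the mean of a periodic function and $\mu(X)$ for the density of a periodic set. A sum $\sum^*$ over a periodic family is the sum over one period divided by the length of that period. For example, $B(d,r)$ consists of $d$ intervals of length $2r/d$ per unit time, and $\mu(B(d,r))=2r$. This gives the \emph{Union Bound}
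\[
\Lo(V,v)\ge\frac1{2(|V|-1)}.
\]

\subsection{The Lonely Runner Conjecture}

The following conjecture goes back to work of Wills on Diophantine approximation and of Cusick on view obstruction.

\begin{conjecture}[Wills \cite{Wil}, Cusick \cite{Cus}]\label{lrc}
If $|V|=n\ge2$, then $\Lo(V,v)\ge1/n$ for every $v\in V$.
\end{conjecture}

Its history is surveyed in \cite{PS2}. Recent work treats up to fifteen runners \cite{All} and integer relative speeds up to $(2+\eps)n$ \cite{Two}. For arbitrary speeds, the Union Bound has been improved in lower order terms, by Perarnau and Serra \cite{PS1} and Tao \cite{Tao} among others. The strongest published estimate that we know of is the following.

\begin{theorem}[Bedert \cite{Bed}]
If $|V|=n$, then $\Lo(V,v)\ge\frac1{2n}+n^{-5/3-o(1)}$ for every $v\in V$.
\end{theorem}

\subsection{Finding Some Lonely Runner}

Spencer asked whether the conclusion of Conjecture \ref{lrc} can be proved for even one runner.

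\begin{conjecture}[Spencer; see \cite{PS1,PS2}]\label{spencer}
If $|V|=n\ge2$, then $\Lo(V,v)\ge1/n$ for some $v\in V$.
\end{conjecture}

Perarnau and Serra \cite{PS1} studied this question by means of dynamic interval graphs. To our knowledge, no general bound with leading constant above $\frac12$ has been published for it either. Our main result gives the constant $\frac34$, and it does so for a positive proportion of the runners.

\begin{theorem}\label{main}
For every $c<\frac34$ there are $\kappa>0$ and $n_0$ with the following property. If $V\subseteq\R$ and $|V|=n\ge n_0$, then at least $\kappa n$ elements $v\in V$ satisfy
\[
\Lo(V,v)\ge\frac cn.
\]
\end{theorem}

This closes half of the gap between the Union Bound and Conjecture \ref{spencer}. It does not prove that conjecture, and we explain in Section \ref{sec-further} where the argument stops. Section \ref{sec-app} contains a short application to subsets of $\Z/p\Z$.

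\section{Proof of the Main Result}

In asymptotic statements, $n$ runs through an infinite set of integers, and every object not declared fixed may depend on $n$. We use two results from the literature. The first is \cite[Lemma 2.1]{GW} with $\eps=\frac12$.

\begin{proposition}[Green and Walker \cite{GW}]\label{gw}
Let $0<c_0\le1$ and $0<\lambda\le\frac45$. Let $\omega$ be a finitely supported probability measure on $\Z^2$, and let $(\alpha_i)$, $(\beta_j)$ be probability vectors with
\[
\omega(i,j)\le c_0\lambda^{|i-j|}(\alpha_i\beta_j)^{3/5}\quad\text{for all }i,j.
\]
Then $c_0\ge\frac19$, and there is an integer $k$ with $\sum_{|i-k|+|j-k|\ge2}\omega(i,j)=O(\lambda^3)$.
\end{proposition}

\begin{proposition}[Erd\H os \cite{Erd}]\label{erdos}
The density of the integers with a divisor in $(Y,2Y]$ tends to $0$ as $Y\to\infty$.
\end{proposition}

If $\Lo(V,v)<\delta$, then the intervals of the sets $B(|w-v|,\delta)$ cover the time axis. We want to show that their total density is at least $\frac32$. There are three ingredients.
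\begin{enumerate}
\item Intervals belonging to a pair of large height cannot abut unusually often. This forces density $\frac32$ unless $v$ lies in a short progression containing many speeds (Propositions \ref{box}--\ref{cover}).
\item Inside such a progression, many speeds are alone in their residue class to a modulus near $n$ (Proposition \ref{single}).
\item The speeds outside the progression behave independently of those inside (Proposition \ref{indep}). We can therefore merge the intervals coming from the progression and repeat the first argument.
\end{enumerate}

The proof of the next proposition adapts the method of Koukoulopoulos and Maynard \cite{KM}, in the form given by Green and Walker \cite{GW}.

\begin{proposition}\label{box}
For all $C\ge1$ and $\gamma>0$ there is $C'$ with the following property. Let $D$ be a set of at most $n$ positive rationals with at least $\gamma n^2$ ordered pairs of height at most $Cn$. Then there are a rational $u>0$ and positive integers $X,Y$ with $XY\le C'n$ such that at least $n/C'$ elements of $D$ have the form $ux/y$ with positive integers $x\le X$ and $y\le Y$.
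\end{proposition}

\begin{proof}
Let $p_0$ be a large absolute constant. Let $\mathcal P$ consist of the primes up to $p_0$ and the primes occurring in elements of $D$. Given $P\subseteq\mathcal P$ and integers $k_p,l_p$ for $p\in P$, let $S$ (respectively $S'$) be the set of elements of $D$ with $p$-adic valuation $k_p$ (respectively $l_p$) for all $p\in P$. Call a pair in $S\times S'$ an \emph{edge} if its height is at most $Cn$. Let $\theta$ be the density of edges, and put $h=\prod_{p\in P}p^{|k_p-l_p|}$. Among the choices with at least one edge, take one that maximizes
\[
Q:=1000^{|\{p\in P:\,p\le p_0\}|}\,\theta^{5/2}\,|S|\,|S'|\,h^{9/10}.
\]
The choice $P=\emptyset$ shows that $Q\ge\gamma^{5/2}n^2$.

Let $p\in\mathcal P\setminus P$, and let $\omega,\alpha,\beta$ be the distributions of the $p$-adic valuations on the edges, on $S$ and on $S'$. Adding $p$ to $P$ cannot increase $Q$. So the hypothesis of Proposition \ref{gw} holds with $\lambda=p^{-9/25}\le\frac45$, where $c_0=1000^{-2/5}<\frac19$ if $p\le p_0$, and $c_0=1$ otherwise. Hence $p>p_0$, and there is an integer $k_p=l_p$ such that the valuations $(i,j)$ of all but a proportion $O(p^{-27/25})$ of the edges satisfy $|i-k_p|+|j-k_p|\le1$. As $p_0$ is large, at least half of the edges satisfy this for all $p\in\mathcal P\setminus P$. Keep only those edges. After repeatedly deleting vertices of small degree, we have a nonempty graph whose degrees are at least $\theta|S'|/4$ in $S$ and at least $\theta|S|/4$ in $S'$.

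Put $u=\prod_{\mathcal P}p^{k_p}$ and $u'=\prod_{\mathcal P}p^{l_p}$, and write $u/u'=h_1/h_2$ in lowest terms, so that $h_1h_2=h$. Write the vertices on the two sides as $ux/y$ and $u'x'/y'$ with reduced fractions $x/y$ and $x'/y'$. The ratio along a remaining edge is $h_1xy'/(h_2x'y)$, and this fraction is reduced. Thus
\[
h_1xy'\le Cn\quad\text{and}\quad h_2x'y\le Cn.
\]
Choose a remaining vertex of $S'$ whose numerator $x'=\xi$ is largest, and let $ux/y$ be one of its neighbours. Then $y\le Cn/(h_2\xi)$. All neighbours of $ux/y$ have $x'\le\xi$, so one of them has $y'\ge\theta|S'|/(4\xi)$, whence $x\le4Cn\xi/(h_1\theta|S'|)$. Let $X$ and $Y$ be the integer parts of these bounds for $x$ and $y$. At least $\theta|S|/4$ elements of $D$ then have the required form, and
\[
\frac{\theta|S|}4\le XY\le\frac{4C^2n^2}{h\theta|S'|}.
\]
It follows that $\gamma^{5/2}n^2\le Q\ll C^2\theta^{1/2}h^{-1/10}n^2$. With constants depending on $C$ and $\gamma$, this gives $\theta\gg1$ and $h\ll1$. The lower bound for $Q$ then gives $|S|,|S'|\gg n$, and the result follows.
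\end{proof}

Call a set $D$ of at most $n$ positive rationals \emph{sparse} if, for every fixed $L$,
\[
\max_{u>0}|D\cap\{u,2u,\ldots,Lnu\}|=o(n).
\]

\begin{proposition}\label{clean}
Fix $C\ge1$ and $\gamma>0$, and let $D$ be sparse. Then $D=D_0\sqcup D_1$, where $D_0$ has fewer than $\gamma n^2$ ordered pairs of height at most $Cn$, and $\mu(B(D_1,1/n))=o(1)$.
\end{proposition}

\begin{proof}
Repeatedly remove the subset supplied by Proposition \ref{box}. After at most $C'$ steps, we reach a suitable $D_0$. A removed subset lies among the first $Y!\,C'n$ multiples of $u/Y!$, so sparseness forces $Y\to\infty$ at each step.

Fix $\eps>0$. For a given $x\le X$, the sets $B(ux/y,1/n)$ with $y\le\eps Y$ have total density at most $2\eps Y/n$. If $t$ lies in one with $\eps Y<y\le Y$, then $uxt$ is within $Y/n$ of an integer having a divisor in $(\eps Y,Y]$. By Proposition \ref{erdos}, such $t$ have density $o(Y/n)$. Summing over $x$ bounds the contribution of one step by $2C'\eps+o(1)$, and $\eps$ is arbitrary.
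\end{proof}

Let $\tau>0$. For a bounded open interval $I$, put $\rho(I):=\min\{\tau,|I|/2\}$. If $I=(a,b)$ and $I'=(a',b')$ with $a<a'<b<b'$, we call $z=b-a'$ their \emph{overlap} and put
\[
\psi(I,I'):=(\rho(I)+\rho(I')-z)_+.
\]
In every other case, put $\psi(I,I')=0$. The reason for truncating at $\tau$ is the identity
\begin{equation}\label{integral}
\int_0^{\min\{|I|,|I'|\}}(\rho(I)+\rho(I')-z)_+\,dz=2\rho(I)\rho(I').
\end{equation}
To check it, let $|I|\le|I'|$. If $|I|\ge2\tau$, both sides are $2\tau^2$. Otherwise $\rho(I)=|I|/2\le\rho(I')$, and the integral is $|I|\rho(I')$.

\begin{proposition}\label{chain}
Let $\mathcal F$ be a periodic, locally finite family of bounded open intervals. Call an endpoint \emph{exposed} if it lies in no member of $\mathcal F$. Then
\[
\mu\Bigl(\bigcup\mathcal F\Bigr)\le\sums_I\bigl(|I|-2\rho(I)\bigr)+\sums_{I,I'}\psi(I,I')+\sums_{(I,e)}\rho(I),
\]
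where the last sum is over the members $I$ and their exposed endpoints $e$.
\end{proposition}

\begin{proof}
It suffices to prove the corresponding inequality for finite families, since restriction to a long interval only introduces bounded boundary terms. Take a minimal subfamily with the same union and order it from left to right. No member contains another, and no point lies in three members. So the measure of the union is the total length minus the overlaps of consecutive members. Split each length as $\rho(I)+(|I|-2\rho(I))+\rho(I)$, and assign the two outer terms to the endpoints. Every endpoint is either exposed or belongs to one overlap $z$, and such an overlap contributes $\rho(I)+\rho(I')-z\le\psi(I,I')$. All remaining terms in the stated bound are nonnegative.
\end{proof}

The next proposition is the source of the constant $\frac32$. For intervals of equal length, the calculation is essentially that of Aistleitner, Blomer and Radziwi\l\l\ for gaps in sequences with Poisson pair correlations (see \cite{AC}). Pairwise correlations of runners were used earlier in \cite{PS1,Tao}.

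\begin{proposition}\label{cover}
Fix $\frac12\le c<\frac34$ and $0<\eta<\frac1{10}$, and put $\delta=c/n$ and $\delta'=(1+\eta)\delta$. Let $R$ be a set of at most $n$ rationals, let $v\notin R$ be rational, and assume that $D=D(v,R)$ is sparse. Let $\tau>0$ satisfy
\begin{equation}\label{tau}
\sum_{w\in R}m_{|w-v|}=1,\qquad\text{where }m_d:=2\min\{\tau d,\delta'\}.
\end{equation}
Then there is a periodic set $X$ with $\mu(X)=o(1)$ for which the following holds. If $\J$ is a periodic, locally finite family of disjoint bounded open intervals with $B(D,\delta)\cup\bigcup\J=\R$, then
\[
\frac32\le\mu\Bigl(\bigcup\J\Bigr)+2\delta|R|+\sums_{(J,e)}\bigl(K(J,e)-\rho(J)+\tau1_X(e)\bigr)+7\eta+o(1),
\]
uniformly in $\J$. The sum is over all $J\in\J$ and both endpoints $e$ of $J$. For a right endpoint,
\[
K(J,e):=\frac1{\delta'-\delta}\int_\delta^{\delta'}\sum_{w\in R}\sum_I\psi(J,I)\,dr,
\]
where $I$ runs over the intervals of $B(|w-v|,r)$. For a left endpoint, $\psi(I,J)$ replaces $\psi(J,I)$.
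\end{proposition}

\begin{proof}
Note that $\delta'<1/n$. Apply Proposition \ref{clean} with $C=2/\eta^2$ and $\gamma=\eta^2$, and put $X=B(D_1,\delta)$. For $r\in[\delta,\delta']$, let $\mathcal F_r$ consist of $\J$ and the intervals of the sets $B(d,r)$ with $d\in D_0$. Every point not covered by $\mathcal F_r$ lies in $X$. We apply Proposition \ref{chain} to $\mathcal F_r$, average over $r$, and estimate the three sums.

\smallskip
\emph{The first sum.} By \eqref{tau}, it is at most
\[
\mu\Bigl(\bigcup\J\Bigr)-\sums_{(J,e)}\rho(J)+2\delta'|R|-1.
\]

\emph{The second sum.} Pairs involving $\J$ contribute at most $\sum^*K(J,e)$. Now take distinct $d,d'\in D_0$, and write $d=ga$ and $d'=gb$ with coprime positive integers $a,b$. Put $H=a+b$. The differences between centres of intervals of $B(d',r)$ and of $B(d,r)$ are the numbers $k/(gab)$ with $k\in\Z$, and each occurs $g$ times per unit time. The corresponding overlap is $z=(rH-k)/(gab)$. A nonzero term requires $1\le k<rH$, so there is no contribution unless $\delta'H>1$.

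Let $\psi_0(z)$ be the integrand in \eqref{integral} for the lengths $2\delta'/d$ and $2\delta'/d'$, extended by zero outside the range of integration. The contribution of $(d,d')$ is at most
\[
g\sum_{k\in\Z}\psi_0\Bigl(\frac{rH-k}{gab}\Bigr).
\]
This is a nonnegative function of $r$ with period $1/H$. By \eqref{integral}, its mean is $dd'\int\psi_0=\frac12m_dm_{d'}$. Its average over $[\delta,\delta']$ is therefore at most
\[
\frac12m_dm_{d'}\Bigl(1+\frac1{\eta\delta H}\Bigr).
\]
We have $1/(\eta\delta H)\le\eta$ if $H>Cn$. Fewer than $\eta^2n^2$ other pairs contribute, and for them $1/(\eta\delta H)\le2/\eta$. Since $m_d\le2/n$, all pairs from $D_0$ together contribute at most $\frac12+5\eta$.

\smallskip
\emph{The third sum.} Exposed endpoints of members of $\J$ lie in $X$, and they contribute at most $\sum^*\tau1_X(e)$. Let $U(r)$ be the density of the set not covered by $\mathcal F_r$. This function is continuous and piecewise linear. For all but finitely many $r$, the number $-U'(r)$ is the sum $\sum^*1/d$ over the exposed endpoints of the sets $B(d,r)$ with $d\in D_0$. Since $\rho(I)\le\delta'/d$, these endpoints contribute on average at most $\delta'U(\delta)/(\delta'-\delta)\le2\mu(X)/\eta=o(1)$.

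\smallskip
The three sums total at least $1-\mu(X)$, and $2\delta'|R|\le2\delta|R|+2\eta$. This gives the result.
\end{proof}

We now turn to speeds that lie in a short progression.

\begin{proposition}\label{single}
Fix $C\ge1$, and let $A\subseteq\Z\cap[0,Cn]$ with $n/C\le|A|\le n$. Then there are $\gg n^2$ pairs $(v,q)$, with $v\in A$ and $n<q<\frac65n$, such that no other element of $A$ is congruent to $v$ modulo $q$.
\end{proposition}

\begin{proof}
Suppose that there are only $o(n^2)$ such pairs along a subsequence. Give the profinite integers $\widehat\Z$ their Haar probability measure. Along a further subsequence, the measures on $\widehat\Z\times\R$ that put mass $1/n$ at $(v,v/n)$ for each $v\in A$ converge weakly. The limit has a density $f$ that is supported on $\widehat\Z\times[0,C]$ and satisfies $0\le f\le1$ and $0<\int f\le1$. Put $\Sigma=\R\times(1,\frac65)$. We first show that, for almost all $x\in\widehat\Z$ and $(y,s)\in\Sigma$,
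\begin{equation}\label{partner}
f(x,y)>0\quad\Longrightarrow\quad\sum_{k\ne0}f(x+k,y+ks)\ge1.
\end{equation}

Let $\mathcal B$ be the product of a residue class in $\widehat\Z$ and a rectangle in $\Sigma$, and fix a positive integer $W$. The number of pairs $(v,q)$ with $v\in A$, $q\equiv1\pmod W$ and $(v,v/n,q/n)\in\mathcal B$ is $\frac{n^2}W\int_{\mathcal B}f(x,y)+o(n^2)$. All but $o(n^2)$ of them have $v'=v+kq\in A$ for some $0<|k|\le C$. For a given $k$, count these through the pairs $(v,v')\in A^2$ with $v'\equiv v+k\pmod{kW}$. By weak convergence of the product measures, their number is
\[
\frac{n^2}W\int_{\mathcal B}f(x,y)\,f^{(kW)}(x+k,y+ks)\,dx\,dy\,ds+o(n^2),
\]
where $f^{(N)}$ is the average of $f$ over cosets of $N\widehat\Z$ in the first variable. As $W$ tends to infinity through the factorials, $f^{(kW)}\to f$ in $L^1$. Hence
\[
\int_{\mathcal B}f(x,y)\le\int_{\mathcal B}f(x,y)\sum_{k\ne0}f(x+k,y+ks)
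\]
for every $\mathcal B$, which proves \eqref{partner}.

For a given $x$, put $f_k=f(x+k,\cdot)$, $\pi_k(y,s)=y+ks$ and $N=\sum_kf_k\circ\pi_k$. This sum is locally finite on $\Sigma$. Translating \eqref{partner}, we see that for almost every $x$ and every $j\in\Z$,
\begin{equation}\label{partner2}
f_j\circ\pi_j>0\quad\Longrightarrow\quad\sum_{k\ne j}f_k\circ\pi_k\ge1\qquad\text{almost everywhere on }\Sigma.
\end{equation}
Thus $N=0$ or $N\ge1$ almost everywhere. Also $\int_{\widehat\Z}\int_0^sN\,dy\,dx=\int f<s$. So for a set of $x$ of positive measure, \eqref{partner2} holds and $N$ vanishes on a subset of $\Sigma$ of positive measure. Fix such an $x$, and let $p=(y_0,s_0)$ be a density point of that subset.

The zero set of each $f_k$ has density one at $\pi_k(p)$. Fix $j$, let $\eps$ be small, and let $|\theta-\pi_j(p)|<\eps$. On the segment $\{\pi_j=\theta,\ |s-s_0|<\eps\}$, each of the finitely many relevant $\pi_k$ with $k\ne j$ runs through an interval of length at least $2\eps$ that lies within $O(\eps)$ of $\pi_k(p)$. So all the functions $f_k\circ\pi_k$ with $k\ne j$ vanish on most of the segment. By \eqref{partner2} and Fubini's Theorem, $f_j$ vanishes almost everywhere near $\pi_j(p)$.

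Let $I_k$ be the largest open interval around $\pi_k(p)$ on which $f_k$ vanishes almost everywhere, and put $\Pi=\Sigma\cap\bigcap_k\pi_k^{-1}(I_k)$. Only finitely many of these conditions matter on a bounded set, so $\Pi$ is a nonempty open convex polygonal region. Suppose that $\Pi\ne\Sigma$. The level lines of different $\pi_k$ have different slopes. Hence $\Sigma$ contains a boundary point of $\Pi$ at which some $\pi_j$ equals an endpoint of $I_j$, while $\pi_k\in I_k$ for all $k\ne j$. Applying \eqref{partner2} near this point contradicts the maximality of $I_j$. So $\Pi=\Sigma$, and every $f_k$ vanishes almost everywhere.

The set of $x$ with this last property has positive measure and is invariant under $x\mapsto x+1$. This map is ergodic on $\widehat\Z$, so $f=0$, a contradiction.
\end{proof}

\begin{proposition}\label{indep}
Fix $C\ge1$, and let $A\subseteq\Z\cap[0,Cn]$. Let $R$ be a set of at most $n$ rationals such that
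\begin{equation}\label{far}
\bigl|R\cap\tfrac1{L!}\Z\cap[-Ln,Ln]\bigr|=o(n)\quad\text{for every fixed }L.
\end{equation}
For $v\in A$, let $g_v:\R/\Z\to[0,1]$ have Lipschitz constant $O(n^2)$. Let $Z\subseteq\R/\Z$ be an arc of length $O(1/n)$. Then
\[
\sum_{v\in A}\sum_{w\in R}\M\bigl[g_v(t)\,1_Z((w-v)t)\bigr]\le|Z|\,|R|\sum_{v\in A}\M[g_v]+o(n).
\]
\end{proposition}

\begin{proof}
Fix a positive integer $L$. By Jackson's Theorem \cite[Chapter III]{Zyg}, there are trigonometric polynomials $G_v$ of degree at most $Ln^2$ with $g_v\le G_v\le g_v+O(1/L)$. Selberg's majorant \cite[Chapter 1]{Mon} is a trigonometric polynomial $S\ge1_Z$ of degree at most $Ln$ and mean at most $|Z|+1/(Ln)$. Since $S\ge0$, its coefficients are $O(1/n)$. Replace $g_v$ and $1_Z$ by these majorants and expand $S$. The constant term gives the stated main term with an error $O(n/L)$. The other terms total at most
\[
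O(1/n)\sum_{0<|k|\le Ln}\ \sum_{w\in R}|\Gamma(k,w)|,
\]
where $\Gamma(k,w)=\M[F_k(t)e^{2\pi ikwt}]$ and $F_k(t)=\sum_{v\in A}G_v(t)e^{-2\pi ikvt}$.

We have $\Gamma(k,w)=0$ unless $kw$ is an integer with $|kw|\le(C+1)Ln^2$. If $w$ has denominator above $L'$, or if $|w|>L'n$, this leaves $O_L(n/L')$ nonzero values of $k$. By \eqref{far}, only $o(n^2)$ terms are nonzero.

For $k\ne0$, distinct $w$ give distinct frequencies $kw$. Let $\Phi$ be the Fej\'er kernel with $\Phi(0)=2Ln$. It is nonnegative, it has mean $1$, and its Fourier coefficients are nonnegative and at least $\frac12$ for $|k|\le Ln$. Bessel's inequality gives
\[
\sum_{k,w}|\Gamma(k,w)|^2\le\sum_{|k|\le Ln}\M\bigl[|F_k|^2\bigr]\le2\sum_{v,v'\in A}\M\bigl[G_v(t)G_{v'}(t)\Phi((v-v')t)\bigr]=O_L(n^2).
\]
By the Cauchy--Schwarz inequality, the nonconstant terms total $o(n)$. Since $L$ is arbitrary, the result follows.
\end{proof}

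\begin{proof}[Proof of Theorem \ref{main}]
We may assume $c\ge\frac12$. Put $\delta=c/n$, and fix $\eta>0$ with
\begin{equation}\label{eta}
2c+9\eta<\tfrac32.
\end{equation}
If the theorem fails, then there is a sequence of sets $V$ with $|V|=n\to\infty$, and of subsets $V_0\subseteq V$ with $|V\setminus V_0|=o(n)$, such that $\Lo(V,v)<\delta$ for all $v\in V_0$.

We may take the speeds to be rational. Indeed, by Kronecker's Theorem, the line spanned by the vector of speeds is dense, modulo $\Z^n$, in the smallest rational subspace containing it. That subspace contains a rational vector with distinct coordinates, and passing to this vector increases the loneliness of no runner. We now have
\begin{equation}\label{covered}
B\bigl(D(v,V\setminus\{v\}),\delta\bigr)=\R\quad\text{for all }v\in V_0.
\end{equation}

\begin{claim}\label{c1}
There is a fixed integer $C_0$ such that, for large $n$, every $v\in V_0$ lies in a progression that has at most $C_0n$ terms and contains at least $n/C_0$ elements of $V$.
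\end{claim}

\begin{proof}[Proof of Claim \ref{c1}]
Otherwise, along a subsequence, we can choose $v\in V_0$ so that $D(v,R)$ is sparse, where $R=V\setminus\{v\}$. By \eqref{covered}, we have $2\delta|R|\ge1$, so some $\tau$ satisfies \eqref{tau}. Proposition \ref{cover} with $\J=\emptyset$ gives $\frac32\le2c+7\eta+o(1)$, contrary to \eqref{eta}.
\end{proof}

\begin{claim}\label{c2}
After passing to a subsequence and applying a rational affine map to the speeds, we can write $V=A\sqcup R$ so that, for some fixed $C\ge1$, the following hold.
\begin{enumerate}
\item[(a)] $A\subseteq\Z\cap[0,Cn]$ and $|A|\ge n/C$.
\item[(b)] $R$ satisfies \eqref{far}.
\item[(c)] $D(v,R)$ is sparse, uniformly over all but $o(n)$ elements $v\in A$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{c2}]
For a progression $P$ with first term $p$ and difference $u>0$, put
\[
P^{[L]}:=p+u\bigl(\tfrac1{L!}\Z\cap[-Ln,Ln]\bigr).
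\]
This progression has $O_L(n)$ terms. Suppose that $P$ and $P'$ have at most $Ln$ terms each and share at least $n/L\ge2$ terms. Consecutive common terms then differ by $au=bu'$, where $u'$ is the difference of $P'$ and $a,b\le2L^2$ are positive integers. Therefore
\begin{equation}\label{absorb}
P\cup P'\subseteq P^{[3L^3]}.
\end{equation}

Among the progressions in Claim \ref{c1}, choose a maximal family in which any two share fewer than $n/(2C_0^2)$ elements of $V$. It has fewer than $2C_0$ members, since $2C_0$ members would cover more than $n$ elements of $V$. By maximality and \eqref{absorb}, the set $V_0$ is covered by fewer than $2C_0$ progressions $Q_1,Q_2,\ldots$, each having $O(n)$ terms and containing at least $n/C_0$ speeds.

Let $N_i$ be the least number of terms in a progression containing $Q_1\cup Q_i$. Pass to a subsequence on which each $N_i/n$ is bounded or tends to infinity, and call $Q_i$ \emph{far} in the second case. By \eqref{absorb}, the $Q_i$ that are not far lie in a single progression $P$ with $O(n)$ terms. For far $Q_i$, \eqref{absorb} also gives
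\begin{equation}\label{apart}
|Q_i^{[L]}\cap P^{[L]}|=o(n)\quad\text{for every fixed }L.
\end{equation}
Normalize $P$ to have first term $0$ and difference $1$, which does not change loneliness. Put $A=V\cap P$ and $R=V\setminus P$. Then (a) holds. All but $o(n)$ elements of $R$ lie in far progressions, so \eqref{apart} gives (b).

Finally, fix $L$, and suppose that a progression through $v\in A$ with at most $Ln$ terms contains $n/L$ elements of $R$. It shares $\gg_Ln$ terms with some far $Q_i$, so $v\in Q_i^{[L']}$ with $L'=O_L(1)$. By \eqref{apart}, this happens for only $o(n)$ elements $v$. Letting $L$ grow slowly with $n$ gives (c).
\end{proof}

\begin{claim}\label{c3}
$2\delta|R|\ge1-o(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c3}]
Take the pairs $(v,q)$ from Proposition \ref{single} with $v\in V_0$. There are $\gg n^2$ of them. For each such pair and each reduced fraction $a/q$, place a tent function of height $1$ and radius $1/(12Cn^2)$ at $a/q$. Let $g_v$ be the sum of the tents belonging to $v$. Their supports are disjoint. Since $\sum_{n<q<2n}1/\varphi(q)=O(1)$, the Cauchy--Schwarz inequality gives $\sum_{(v,q)}\varphi(q)\gg n^3$. Hence $\sum_v\M[g_v]\gg n$.

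If $g_v(t)>0$ and $v'\in A\setminus\{v\}$, then
\[
\|(v'-v)t\|\ge\frac1q-\frac1{12n}>\frac3{4n}>\delta.
\]
By \eqref{covered}, some $w\in R$ must have $\|(w-v)t\|<\delta$. Proposition \ref{indep} now gives
\[
\sum_v\M[g_v]\le2\delta|R|\sum_v\M[g_v]+o(n).\qedhere
\]
\end{proof}

There are at most $(2n/T+1)n$ pairs $(v,w)\in A\times R$ with $|w-v|<n/T$. Fix $T\ge1$ so large that, for at least half of the $v\in A$, there are at most $\eta n/4$ such $w$. Let $A'$ consist of those of these $v$ that lie in $V_0$ and satisfy (c). Then $|A'|\gg n$. For $v\in A'$ and $\tau=T/n^2$, Claim \ref{c3} shows that the sum in \eqref{tau} is at least
\[
2\delta'\bigl(|R|-\eta n/4\bigr)\ge1+\eta/2-o(1).
\]
So \eqref{tau} holds for some $\tau=\tau_v\le T/n^2$.

We now merge the intervals coming from $A$. Put $\sigma_0=\eta/(Cn^2)$ and, for $v\in A'$,
\[
E_v:=B\bigl(D(v,A\setminus\{v\}),\delta\bigr),\qquad E_v^+:=E_v+(-\sigma_0,\sigma_0).
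\]
The set $E_v$ has period $1$ and is a union of at most $Cn^2$ intervals per period. Thus
\begin{equation}\label{Eplus}
\mu(E_v^+)\le2\delta|A|+2\eta,
\end{equation}
which is less than $1$ by Claim \ref{c3}. So the components of $E_v^+$ are bounded, and each has length at least $2\sigma_0$.

Choose $\sigma\in(-\sigma_0,\sigma_0)$ at random with density $\sigma_0^{-1}(1-|\sigma|/\sigma_0)$, and let $\J_v$ be the family of components of $E_v^++\sigma$. This family covers $E_v$. By \eqref{covered}, Proposition \ref{cover} applies to $v$, $R$, $\tau_v$ and $\J_v$, with a set $X_v$ that does not depend on $\sigma$. The $o(1)$ terms are uniform over $v\in A'$, since the proposition applies to every sequence of choices of $v$. Right endpoints of $\J_v$ are at least $2\sigma_0$ apart, and so are left endpoints. Therefore
\begin{equation}\label{exposed}
\mathbb E_\sigma\sums_{(J,e)}\tau_v1_{X_v}(e)\le\frac{2\tau_v\,\mu(X_v)}{\sigma_0}=o(1).
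\end{equation}

\begin{claim}\label{c4}
$\displaystyle\sum_{v\in A'}\mathbb E_\sigma\sums_{(J,e)}\bigl(K(J,e)-\rho(J)\bigr)\le o(n)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c4}]
We treat right endpoints, as left endpoints are symmetric. Fix $b\in[c,(1+\eta)c]$, and consider the radius $r=b/n$ in the definition of $K$. To $v\in A'$ and a component $J$ of $E_v^+$ with right endpoint $e\in\R/\Z$, attach the parameter
\[
\alpha(v,e)=(\alpha_1,\alpha_2,\alpha_3):=\bigl(v/n,\ n^2\tau_v,\ \min\{n^2|J|,2T\}\bigr).
\]
It lies in the compact box $\mathcal K=[0,C]\times[0,T]\times[2\eta/C,2T]$.

Suppose that a translate of $J$ has right endpoint $t$. Let $w\in R$, put $\beta=w/n$, and let $\xi/n\in[-\frac12,\frac12)$ be congruent to $(w-v)t$ modulo $1$. The contribution of $w$ to the integrand of $K$ is $n^{-2}\Psi(\alpha,\beta,\xi)$, where
\[
\Psi=\Bigl(\min\Bigl\{\alpha_2,\frac{\alpha_3}2\Bigr\}+\min\Bigl\{\alpha_2,\frac b{|\beta-\alpha_1|}\Bigr\}-\zeta\Bigr)_+,\qquad
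\zeta=\frac{b+\operatorname{sgn}(\beta-\alpha_1)\xi}{|\beta-\alpha_1|},
\]
if $|\xi|<b$, $\beta\ne\alpha_1$ and $\zeta<\alpha_3$, and $\Psi=0$ otherwise. Here $\zeta$ is $n^2$ times the overlap. The cap $2T$ in $\alpha_3$ has no effect, since $\alpha_2\le T$. The function $\Psi$ is bounded on the compact space $\Omega=\mathcal K\times[-\infty,\infty]\times[-1,1]$. For each $(\alpha,\beta)$, it is continuous at $(\alpha,\beta,\xi)$ for all but at most three values of $\xi$.

Put $\phi(t)=(1-\|t\|/\sigma_0)_+$. Define measures $\nu_n$ and $\nu_n'$ on $\Omega$ by
\begin{align*}
\nu_n(F)&=\frac1n\sum_{v,e}\sum_{w\in R}\M\bigl[\phi(t-e)\,F(\alpha(v,e),w/n,\xi)\bigr],\\
\nu_n'(F)&=\frac1n\sum_{v,e}\sum_{w\in R}\frac{\sigma_0}n\int_{-1}^1F(\alpha(v,e),w/n,\xi)\,d\xi.
\end{align*}
In the first line, $\xi$ depends on $t$ as above, and $F$ is taken to be zero when $|\xi|>1$. For a given $v$, the tents $\phi(t-e)$ do not overlap. So Proposition \ref{indep} applies to any subset of $R$ and to any partial sums $g_v$ of these tents. It gives $\nu_n(\mathcal B)\le\nu_n'(\mathcal B)+o(1)$ for every box $\mathcal B\subseteq\Omega$. The masses of the $\nu_n'$ are bounded, and hence so are those of the $\nu_n$.

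Along any subsequence on which both sequences converge weakly, the limits therefore satisfy $\nu\le\nu'$. Also $\nu'$ is the product of a measure in $(\alpha,\beta)$ with Lebesgue measure in $\xi$. So the discontinuities of $\Psi$ form a null set for both limits, and we conclude that
\[
\nu_n(\Psi)\le\nu_n'(\Psi)+o(1).
\]
The expected total contribution of the right endpoints at radius $r$ is $\nu_n(\Psi)/(n\sigma_0)$, and $1/(n\sigma_0)=O(n)$. By \eqref{integral} and \eqref{tau},
\[
\frac{\nu_n'(\Psi)}{n\sigma_0}=\sum_{v,e}\rho(J)\sum_{w\in R}2\min\{\tau_v|w-v|,r\}\le\sum_{v,e}\rho(J).
\]
Since $\nu_n(\Psi)$ is bounded uniformly in $b$, we may average over $b$ by dominated convergence. This proves the claim.
\end{proof}

Average the inequality of Proposition \ref{cover} over $\sigma$ and over $v\in A'$. Using \eqref{Eplus}, \eqref{exposed}, Claim \ref{c4} and $|A'|\gg n$, we obtain
\[
\frac32\le2\delta|A|+2\delta|R|+9\eta+o(1)=2c+9\eta+o(1).
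\]
This contradicts \eqref{eta} and completes the proof of Theorem \ref{main}.
\end{proof}

\subsection{Remaining Questions}\label{sec-further}

Conjecture \ref{spencer} remains open. The constant $\frac34$ comes from Proposition \ref{cover}, which uses only upper bounds for the frequency of overlaps between two sets $B(d,r)$. Reaching the constant $1$ along these lines would mean replacing $\frac32$ by $2$ there, and we expect that this needs more information than such upper bounds provide. Our proof also uses compactness, so it gives no explicit values of $\kappa$ and $n_0$.

It is natural to ask whether the bound $(\frac34-o(1))/n$ holds for every runner. Our argument does not show this. Proposition \ref{single} finds many elements that are alone in a residue class, but it says nothing about a prescribed element. Proposition \ref{indep} also relies on averaging over $v$.

\section{An Application to Dilates Modulo a Prime}\label{sec-app}

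Theorem \ref{main} shows that many elements of a small subset of $\Z/p\Z$ can be isolated by dilation.

\begin{theorem}
Let $0<c<\frac34$. There is $\kappa>0$ such that the following holds for all large $n$ and all primes $p\ge p_1(n,c)$. If $A\subseteq\Z/p\Z$ and $|A|=n$, then at least $\kappa n$ elements $a\in A$ admit a nonzero $k\in\Z/p\Z$ with
\[
\Bigl\|\frac{k(a'-a)}p\Bigr\|\ge\frac cn\quad\text{for all }a'\in A\setminus\{a\}.
\]
In particular, if $I=\{0,1,\ldots,m\}$ with $m<cp/n$, then every element of $ka+I$ has exactly one representation as $ka'+i$ with $a'\in A$ and $i\in I$.
\end{theorem}

\begin{proof}
By Dirichlet's Theorem, some nonzero dilate of $A$ is represented by a set $V$ of integers of absolute value at most $2p^{1-1/n}$. Fix $c<c'<c''<\frac34$, and apply Theorem \ref{main} to $V$ with $c''$. For at least $\kappa n$ elements $v\in V$, there is a time $t$ with $\|(w-v)t\|\ge c'/n$ for all $w\in V\setminus\{v\}$. Rounding $t$ to the nearest multiple of $1/p$ changes each of these distances by at most $2p^{-1/n}$, which is less than $(c'-c)/n$ for large $p$.
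\end{proof}

\end{document}
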